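\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
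\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}

\title[Upper bounds on Ricci curvature]{Upper bounds on Ricci curvature, Ding stability and divisorial measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the first Chern class of an ample line bundle $L$ on a projective manifold $X$ contains a K\"ahler metric $\om$ with $\Ric(\om)<\la\om$, for a given $\la>0$. The answer is a correspondence of Yau--Tian--Donaldson type: $K_X+\la L$ must be ample, and each test configuration must become Ding stable, with a uniform margin, once a suitable effective divisor is subtracted from $K_X$. This gives a valuative formula for the least upper bound on the Ricci curvature in $c_1(L)$, the counterpart of the formula for the greatest lower bound in terms of the stability threshold. As applications, we compute this invariant for all polarized toric manifolds, and prove that every polarized manifold of dimension $n$ carries a K\"ahler metric $\om\in c_1(L)$ with $\Ric(\om)<(n+1)^2\om$.
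\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, and $L$ an ample line bundle on $X$. We normalize the Ricci form of a K\"ahler metric so that it represents $c_1(X)$. If some $\om\in c_1(L)$ satisfies $\Ric(\om)>\la\om$, then $-K_X-\la L$ is ample. If it satisfies $\Ric(\om)<\la\om$, then $K_X+\la L$ is ample. For $\la\le0$ both implications can be reversed, by the theorems of Aubin and Yau~\cite{Aub78,Yau78}. For $\la>0$ neither can, and one would like to know what the missing conditions are.

For lower bounds the answer is known. The greatest Ricci lower bound of a Fano manifold was studied in~\cite{Tia92,Rub08,Sze11}, and computed in the toric case in~\cite{Li11}. It was then shown in~\cite{BBJ21,CRZ19} that the missing condition is governed by the stability threshold $\delta(L)$ of~\cite{FO18,BlJ20}.

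For upper bounds, no characterization seems to have been available, even conjecturally. The problem is to solve
\[
\Ric(\om)=\la\om-\gamma
\]
for \emph{some} K\"ahler form $\gamma\in c_1(K_X+\la L)$. The twisting form now has the wrong sign, so the convexity of the Ding and Mabuchi functionals is no longer available. K.~Zhang~\cite{Zha24} proved that the equation can be solved for every $\gamma$ when $\la<\delta(L)$. This gives no information if $\delta(L)$ is at most the nef threshold
\[
\tau(L):=\inf\{\la\in\R\mid K_X+\la L\text{ is ample}\},
\]
as happens for a K-unstable Fano manifold with its anticanonical polarization.

In this paper we solve the problem for arbitrary polarizations. In particular, we give an algebraic formula for the \emph{least upper Ricci bound}
\[
\la_+(L):=\inf\{\la\in\R\mid \Ric(\om)<\la\om\text{ for some K\"ahler form }\om\in c_1(L)\}.
\]
The set on the right is the open interval $(\la_+(L),+\infty)$, so nothing is lost by taking $\la$ rational. When $K_X$ is nef, the results just quoted give $\la_+(L)=\tau(L)\le0$. The case of interest is therefore $\tau(L)>0$.

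\subsection*{The upper Ding functional}
Following~\cite{BHJ17}, we view an ample test configuration for $(X,L)$ as a function $\phi$ on the set $\Xdiv$ of divisorial valuations. Write $\cH^\NA$ for the set of these functions, $E^\NA$ for the non-Archimedean Monge--Amp\`ere energy, $J^\NA(\phi)=\sup\phi-E^\NA(\phi)$, and $A(v)$ for the log discrepancy of $v\in\Xdiv$. If $K_X+\la L$ is ample, we set
\[
D^+_\la(\phi):=\sup_{B}\ \inf_{v\in\Xdiv}\bigl(A(v)+v(B)+\la\phi(v)\bigr)-\la E^\NA(\phi),
\]
where $B$ runs over the effective $\Q$-divisors that are $\Q$-linearly equivalent to $K_X+\la L$. For fixed $B$, this expression is the non-Archimedean Ding functional of $(X,-B)$, a log Fano pair with negative boundary.

\begin{thmA}
Let $(X,L)$ be a polarized manifold and $\la\in\Q_{>0}$. The following are equivalent:
\begin{itemize}
\item[(i)] there is a K\"ahler form $\om\in c_1(L)$ with $\Ric(\om)<\la\om$;
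\item[(ii)] $K_X+\la L$ is ample, and $D^+_\la\ge\e J^\NA$ on $\cH^\NA$ for some $\e>0$.
\end{itemize}
\end{thmA}

No assumption is made on the automorphism group. It is essential that $B$ may depend on the test configuration: already on $\P^n$, no single pair $(X,-B)$ is Ding semistable (Example~\ref{ex:Pn}).

\subsection*{A valuative formula}
A \emph{divisorial measure} is a probability measure $\mu$ on $\Xdiv$ with finite support. For such a measure and an ample $\Q$-line bundle $M$, set
\[
A(\mu):=\int A\,d\mu,\qquad
S_L(\mu):=\sup_{\phi\in\cH^\NA}\Bigl(E^\NA(\phi)-\int\phi\,d\mu\Bigr),\qquad
T_M(\mu):=\sup_{0\le B\sim_\Q M}\int v(B)\,d\mu(v).
\]
The second quantity is the energy of $\mu$ in the sense of~\cite{BJ22,BJ23}. When $\mu$ is a Dirac mass, these are the log discrepancy, the expected vanishing order and the pseudoeffective threshold of a valuation.

\begin{thmB}
If $K_X$ is not nef, then $\la_+(L)$ is the infimum of the rational numbers $\la>\tau(L)$ such that
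\[
A(\mu)+T_{K_X+\la L}(\mu)\ge\la S_L(\mu)
\]
for every divisorial measure $\mu$. In particular, if $X$ is Fano and $L=-K_X$, then
\[
\la_+(L)=\max\Bigl\{1,\ \sup_\mu\frac{T_L(\mu)-A(\mu)}{T_L(\mu)-S_L(\mu)}\Bigr\},
\]
where $\mu$ runs over the divisorial measures other than the Dirac mass at the trivial valuation.
\end{thmB}

The formula leads to bounds that depend only on the dimension.

\begin{corC}
Let $(X,L)$ be a polarized manifold of dimension $n$, and write $\tau=\tau(L)$ and $\delta=\delta(L)$.
\begin{itemize}
\item[(i)] We have $\tau\le\la_+(L)\le\tau+n\max\{\tau-\delta,0\}$. In particular, $c_1(L)$ always contains a K\"ahler form with $\Ric(\om)<(n+1)^2\om$.
\item[(ii)] If $L=-K_X$, then $\la_+(L)=1$ iff $X$ is K-semistable. Otherwise,
\[
1+\frac{1-\delta}{n}\le\la_+(L)\le 1+n(1-\delta)<n+1.
\]
\end{itemize}
\end{corC}

In the toric case the answer is explicit.

\begin{corD}
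Let $(X,L)$ be a polarized toric manifold, with moment polytope $P=\bigcap_i\{\ell_i\ge0\}$. Here the $\ell_i$ are the affine functions with primitive integral linear part that define the facets. If $b$ is the barycenter of $P$, then
\[
\la_+(L)=\max\Bigl\{\tau(L),\ \max_i\frac1{\ell_i(b)}\Bigr\}.
\]
\end{corD}

This should be compared with $\delta(L)=\min_i1/\ell_i(b)$, see~\cite{BlJ20}. On the blow-up of $\P^2$ at one point, for instance, the greatest Ricci lower bound in $c_1(X)$ is $6/7$ by~\cite{Sze11}, and the least upper bound is $6/5$.

\subsection*{Convexity and existence}
Both directions of Theorem~A rest on letting the twisting current vary with the metric. To a K\"ahler potential $\f$ and a section $u$ of $k(K_X+\la L)$ one attaches the integral $\int_X|u|^{2/k}e^{-\la\f}$. For fixed $u$, minus the logarithm of this integral need not be convex along geodesics. Convexity is restored by maximizing over all $u$ with $\int\log|u|\,d\mu=0$, where $\mu$ is any probability measure with bounded density (Theorem~\ref{thm:convex}).

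To prove (i)$\Rightarrow$(ii), we take $\mu$ close to the volume form of the given metric, which makes that metric an approximate critical point. To prove (ii)$\Rightarrow$(i), we use convexity on a space of Bergman metrics to obtain a Moser--Trudinger inequality in which $u$ depends on $\f$. We then solve a minimax problem. Its Euler--Lagrange equation involves an average of several densities, and such averages preserve upper bounds on the Ricci curvature.

\subsection*{Relation to other works}
The closest earlier results are the characterization of Ricci lower bounds in~\cite{BBJ21,CRZ19} and the existence theorem of~\cite{Zha24}. The latter contains the case $\delta>\tau$ of Corollary~C~(i). Our passage from Bergman metrics to arbitrary potentials in \S\ref{sec:MT} follows~\cite{Zha24} and uses two of its estimates.

The non-Archimedean Ding functional is due to Berman~\cite{Berm16}, as is the method of deducing stability from convexity along a geodesic issuing from a solution. We use this functional in the valuative form of~\cite{BHJ17}. Testing stability on divisorial measures is an idea of Boucksom and Jonsson~\cite{BJ23}.

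Theorem~\ref{thm:convex} is a variant of the plurisubharmonic variation of pluricanonical Bergman kernels~\cite{BP08,Tsu11}, in which $\mu$ would be a Dirac mass. We derive it from the optimal extension theorem by the argument of Guan and Zhou~\cite{GZ15}. On Riemann surfaces, spherical metrics with large cone angles along a divisor that is not fixed in advance are studied in~\cite{LSX21}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} recalls the results from the literature that we need. In Section~\ref{sec:ding} we establish the algebraic properties of $D^+_\la$. Section~\ref{sec:int} studies the convexity and asymptotics of pluricanonical integrals. The two implications of Theorem~A occupy Sections~\ref{sec:nec} and~\ref{sec:suff}. Theorem~B and Corollaries~C and~D are proved in Section~\ref{sec:appl}.

\section{Preliminary facts on potentials and valuations}\label{sec:prelim}

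We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\Ric(\nu)=-dd^c\log\nu$ for a smooth volume form $\nu$. Fix a Hermitian metric $h$ on $L$ whose curvature $\om$ is a K\"ahler form, and set $V=(L^n)$. For a $\Q$-line bundle $M$, we denote by $|M|_\Q$ the set of effective $\Q$-divisors $B\sim_\Q M$.

\subsection{Potentials and energy}\label{sec:pot}
Let $\PSH(\om)$ be the set of $\om$-psh functions, with its $L^1$-topology, and $\cH\subset\PSH(\om)$ the set of smooth K\"ahler potentials. Write $\om_\f=\om+dd^c\f$ and $\MA(\f)=V^{-1}\om_\f^n$. The Monge--Amp\`ere energy is
\[
E(\f)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\f\,\om_\f^j\wedge\om^{n-j},
\]
and $\cE^1$ is the space of potentials of finite energy. The following facts can be found in~\cite{BBGZ13}.
\begin{itemize}
\item $E$ is upper semicontinuous, and continuous along decreasing sequences. Every $\f\in\cE^1$ is a decreasing limit of elements of $\cH$, and $E(\f)\le\sup\f$.
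\item The sets $\{\f\in\cE^1\mid\sup\f=0,\ E(\f)\ge-C\}$ are compact.
\item For $\f,\f'\in\cE^1$ we have
\begin{equation}\label{equ:conc}
E(\f')-E(\f)\le\int_X(\f'-\f)\MA(\f).
\end{equation}
\item Let $P(\cdot)$ denote the $\om$-psh envelope. For $\f\in\cE^1$ and $g\in C^0(X)$,
\begin{equation}\label{equ:diff}
\frac{d}{dt}\Big|_{t=0}E(P(\f+tg))=\int_Xg\,\MA(\f).
\end{equation}
\item A potential $\f\in\cE^1$ is determined by $\MA(\f)$ up to a constant.
\end{itemize}

A path $(\f_t)$ is a \emph{subgeodesic} if $(x,z)\mapsto\f_{\operatorname{Re}z}(x)$ is $\om$-psh on the product of $X$ with a strip. Then $\f_t(x)$ is convex in $t$. Any two bounded $\om$-psh functions $\f_0,\f_1$ are joined by a \emph{geodesic} $(\f_t)_{t\in[0,1]}$. This is a subgeodesic along which $E$ is affine, and it satisfies $|\f_t-\f_{t'}|\le|t-t'|\,\|\f_1-\f_0\|_\infty$; see~\cite{Bern15,BBGZ13}.

We also need the Moser--Trudinger inequality of~\cite{BB22}. For every $p>0$ and every smooth volume form $\nu$, there is a constant $C>0$ such that
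\begin{equation}\label{equ:MT}
\log\int_Xe^{-p\f}\,d\nu\le C(1-E(\f))\quad\text{for all }\f\in\cE^1\text{ with }\sup\f=0.
\end{equation}

\subsection{Non-Archimedean metrics and Bergman rays}\label{sec:NA}
Let $\Xdiv$ consist of the trivial valuation $v_\triv$ and of the valuations $c\ord_F$, where $c\in\Q_{>0}$ and $F$ is a prime divisor on a smooth birational model $Y\to X$. We set $A(c\ord_F)=c(1+\ord_F(K_{Y/X}))$ and $A(v_\triv)=0$.

Suppose that $mL$ is very ample. Let $s=(s_1,\dots,s_N)$ be a basis of $H^0(X,mL)$, and let $a\in\R^N$. These data define a bounded function on $\Xdiv$ and a smooth subgeodesic, the \emph{Bergman ray}:
\begin{equation}\label{equ:FS}
\phi^{s,a}(v):=\max_i\bigl(a_i-m^{-1}v(s_i)\bigr),\qquad
\rho^{s,a}_t:=\frac1m\log\sum_ie^{mta_i}|s_i|^2_{h^m}.
\end{equation}
Note that $\sup\phi^{s,a}=\phi^{s,a}(v_\triv)=\max_ia_i$.

The functions $\phi^{s,a}$ with $a\in\Q^N$ form the set $\cH^\NA$. It is identified with the space of positive non-Archimedean metrics of~\cite{BHJ17}, that is, with normal ample test configurations; see~\cite[\S2]{BJ22}. The functionals $E^\NA$, $I^\NA$ and $J^\NA$ are defined in~\cite[\S7]{BHJ17} by intersection numbers. It is shown there that
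\begin{equation}\label{equ:IJ}
J^\NA(\phi)=\sup\phi-E^\NA(\phi)\ge0,\qquad I^\NA-J^\NA\le nJ^\NA.
\end{equation}
By~\cite{BHJ19}, we have
\begin{equation}\label{equ:slope}
E^\NA(\phi^{s,a})=\lim_{t\to+\infty}t^{-1}E(\rho^{s,a}_t).
\end{equation}
Since $E$ is $1$-Lipschitz for the sup norm, the limit exists for all $a\in\R^N$ and is continuous in $a$. We use it to define $E^\NA$ and $J^\NA$ for real weights.

In the next statement, \emph{orthonormal} refers to the norm $\int_X|\cdot|^2_{h^m}\om^n$, and $\bar a:=N^{-1}\sum_ia_i$.

\begin{prop}\label{prop:quant}
Assume that $L$ is very ample, and let $\sigma\in(0,1)$. For each sufficiently large $m$ there is a constant $C$ with the following properties.
\begin{itemize}
\item[(i)] For each $\f\in\cH$ with $\sup\f=0$, there are an orthonormal basis $s$ of $H^0(X,mL)$ and $a\in\R^N$ such that
\[
\bar a\ge E(\f),\qquad\max_ia_i\ge-C,\qquad\int_Xe^{m(\rho^{s,a}_1-\sigma\f)}\om^n=N.
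\]
\item[(ii)] If $s$ is orthonormal and $\max_ia_i=0$, then $\bar a\le\sigma E^\NA(\phi^{s,a})$.
\end{itemize}
\end{prop}

\begin{proof}
For (i), choose an orthonormal basis that is also orthogonal for $\|\cdot\|_\f^2:=\int_X|\cdot|^2_{h^m}e^{-m\sigma\f}\om^n$, and define $a_i$ by $\|s_i\|_\f^2=e^{-ma_i}$. The integral identity is then immediate, and $\bar a\ge E(\f)$ is~\cite[Proposition~4.2]{Zha24}.

Pick $x\in X$ with $\f(x)=0$. The curvature of $h^me^{-m\sigma\f}$ is at least $m(1-\sigma)\om$. For $m$ large, the Ohsawa--Takegoshi theorem therefore gives, as in~\cite{Dem92}, a section $s'\ne0$ with $\|s'\|^2_\f\le C_1|s'(x)|^2_{h^m}$, where $C_1$ is independent of $\f$. The right-hand side is at most $C_2\int_X|s'|^2_{h^m}\om^n$. Hence $\min_ie^{-ma_i}\le C_2$.

For (ii),~\cite[Proposition~4.4]{Zha24} gives $t\bar a\le\sigma E(\rho^{s,a}_t)+(1-\sigma)(\sup\rho^{s,a}_t+1)$. As $\sup\rho^{s,a}_t$ is bounded above for $t\ge0$, we conclude by~\eqref{equ:slope}.
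\end{proof}

\subsection{Divisorial measures}\label{sec:meas}
We use the notation $A(\mu)$, $S_L(\mu)$ and $T_M(\mu)$ of the introduction, and identify a valuation with its Dirac mass. Two facts about $S_L$ are needed; see~\cite[\S9]{BJ22} and~\cite{BJ23}.
\begin{itemize}
\item For $v=c\ord_F$ we have $S_L(v)=cV^{-1}\int_0^\infty\vol(L-xF)\,dx$.
\item If $\phi_j\in\cH^\NA$ and $E^\NA(\phi_j)-\int\phi_j\,d\mu\to S_L(\mu)$, then $(I^\NA-J^\NA)(\phi_j)\to S_L(\mu)$.
\end{itemize}
The stability threshold is $\delta(L)=\inf_{v\ne v_\triv}A(v)/S_L(v)$. It is positive, and $T_L(v)\le(n+1)S_L(v)$; see~\cite{BlJ20}. A Fano manifold is K-semistable iff $\delta(-K_X)\ge1$~\cite{FO18,BlJ20}.

\begin{lem}\label{lem:AST}
Every divisorial measure satisfies $A(\mu)\ge\delta(L)S_L(\mu)$ and $T_L(\mu)\ge\frac{n+1}nS_L(\mu)$.
\end{lem}

\begin{proof}
The first inequality holds because $S_L(\mu)\le\int S_L(v)\,d\mu(v)$.

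For the second, let $\phi=\phi^{s,a}\in\cH^\NA$, pick $i$ with $a_i$ maximal, and set $G:=m^{-1}\dv(s_i)$. Then
\begin{equation}\label{equ:top}
G\in|L|_\Q\quad\text{and}\quad v(G)+\phi(v)\ge\sup\phi\quad\text{for all }v\in\Xdiv.
\end{equation}
Integrating and using~\eqref{equ:IJ}, we get
\[
T_L(\mu)\ge J^\NA(\phi)+E^\NA(\phi)-\int\phi\,d\mu\ge\tfrac1n(I^\NA-J^\NA)(\phi)+E^\NA(\phi)-\int\phi\,d\mu.
\]
It remains to let $\phi$ run through a maximizing sequence for $S_L(\mu)$.
\end{proof}

\section{The upper Ding functional}\label{sec:ding}

From now until the end of Section~\ref{sec:suff}, $\la$ is a positive rational number such that $M:=K_X+\la L$ is ample.

\subsection{Definition and monotonicity}

\begin{defi}
For $\phi=\phi^{s,a}$ and $B\in|M|_\Q$, set
\[
\La_{\la,B}(\phi):=\inf_{v\in\Xdiv}\bigl(A(v)+v(B)+\la\phi(v)\bigr).
\]
The \emph{upper Ding functional} is $D^+_\la(\phi):=\sup_{B\in|M|_\Q}\La_{\la,B}(\phi)-\la E^\NA(\phi)$.
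\end{defi}

Each $\La_{\la,B}$ is $\la$-Lipschitz for the sup norm. An inequality $D^+_\la\ge\e J^\NA$ on $\cH^\NA$ therefore extends to real weights $a$.

\begin{lem}\label{lem:mono}
If $\la'>\la$ is rational, then $D^+_{\la'}\ge D^+_\la+(\la'-\la)J^\NA$.
\end{lem}

\begin{proof}
Let $G$ be as in~\eqref{equ:top}. If $B\in|M|_\Q$, then $B':=B+(\la'-\la)G$ lies in $|K_X+\la'L|_\Q$, and $\La_{\la',B'}(\phi)\ge\La_{\la,B}(\phi)+(\la'-\la)\sup\phi$.
\end{proof}

\begin{exam}\label{ex:Pn}
Let $(X,L)=(\P^n,\mathcal{O}(1))$ and $\la>n+1$, so that the Fubini--Study metric satisfies (i) of Theorem~A. Given $B\in|M|_\Q$, choose homogeneous coordinates $s$ such that $H=\{s_1=0\}$ is not a component of $B$, and set $a=(1,0,\dots,0)$. Testing with $v=\ord_H$ gives
\[
\La_{\la,B}(\phi^{s,a})\le1<\frac\la{n+1}=\la E^\NA(\phi^{s,a}).
\]
Thus $B$ cannot be chosen independently of $\phi$.
\end{exam}

\subsection{A minimax formula}

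\begin{prop}\label{prop:minimax}
We have $D^+_\la\ge0$ on $\cH^\NA$ iff $A(\mu)+T_M(\mu)\ge\la S_L(\mu)$ for every divisorial measure $\mu$.
\end{prop}

\begin{lem}\label{lem:finite}
For each $\phi\in\cH^\NA$ there is a finite set $\Sigma\subset\Xdiv$ such that, for every $B\in|M|_\Q$, the infimum defining $\La_{\la,B}(\phi)$ is attained on $\Sigma$.
\end{lem}

\begin{proof}
Write $\phi=\phi^{s,a}$ with $a$ rational. Let $Y\to X$ be a log resolution of $\sum_i\dv(s_i)$, and let $\sum_jF_j$ be the snc divisor formed by its preimage and the exceptional locus. Given $v\in\Xdiv$, let $v_y$ be the monomial valuation with weights $y_j=v(F_j)$, along the smallest stratum that contains the center of $v$. Then $A(v_y)\le A(v)$, $v_y(B)\le v(B)$ and $\phi(v_y)=\phi(v)$; see~\cite{JM12}. It is therefore enough to consider finitely many cones $\R_{\ge0}^p$ of monomial valuations.

On each cone, $A(v_y)$ is linear in $y$ and $v_y(B)$ is concave. Subdivide the cone, independently of $B$, into finitely many rational polyhedra on which $\phi(v_y)$ is affine. On each of them the function $A(v_y)+v_y(B)+\la\phi(v_y)$ is concave and bounded below. Since the polyhedron contains no line, the infimum is attained at a vertex. We take for $\Sigma$ the set of all these vertices.
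\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minimax}]
Fix $\phi\in\cH^\NA$, and let $\Sigma$ be as in Lemma~\ref{lem:finite}. The vectors $(v(B))_{v\in\Sigma}$ form a bounded set that is stable under rational convex combinations. Its closure is thus compact and convex. The minimax theorem gives
\[
\sup_B\La_{\la,B}(\phi)=\min_\mu\Bigl(A(\mu)+T_M(\mu)+\la\int\phi\,d\mu\Bigr),
\]
where $\mu$ runs over the probability measures on $\Sigma$. For an arbitrary divisorial measure, the expression in parentheses is clearly at least the left-hand side. So the minimum may be taken over all divisorial measures. Subtracting $\la E^\NA(\phi)$ and taking the infimum over $\phi$, we obtain
\[
\inf_{\cH^\NA}D^+_\la=\inf_\mu\bigl(A(\mu)+T_M(\mu)-\la S_L(\mu)\bigr).\qedhere
\]
\end{proof}

\section{Pluricanonical integrals}\label{sec:int}

\subsection{Setup}\label{sec:setup}
Fix a K\"ahler form $\theta\in c_1(M)$. Let $\nu$ be the smooth probability volume form with $\Ric(\nu)=\la\om-\theta$. If $\f\in\cH$ and $\psi\in C^\infty(X)$ satisfy
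\begin{equation}\label{equ:main}
\MA(\f)=e^{\psi-\la\f}\nu,
\end{equation}
then
\begin{equation}\label{equ:ric}
\Ric(\om_\f)=\la\om_\f-(\theta+dd^c\psi).
\end{equation}

The letter $k$ always denotes a positive integer such that $k\la\in\Z$ and $H^0(X,kM)\ne0$. The metric $h$ and the volume form $\nu$ induce a metric $|\cdot|$ on $kM$ with curvature $k\theta$. For $0\ne u\in H^0(X,kM)$ we set
\[
\psi_u:=\tfrac1k\log|u|^2\in\PSH(\theta),\qquad B_u:=\tfrac1k\dv(u),\qquad Z(u,\f):=\int_Xe^{\psi_u-\la\f}\,d\nu.
\]
Every element of $|M|_\Q$ is of the form $B_u$. We denote by $U_k$ the compact set of all $u\in H^0(X,kM)$ with $\sup_X|u|=1$.

The following density statement is well known.

\begin{lem}\label{lem:dense}
The functions $\psi_u$, for all $k$ and $u$, are dense in $\PSH(\theta)$.
\end{lem}

\begin{proof}
By~\cite{Dem92}, it is enough to approximate a smooth, strictly $\theta$-psh function $\psi$. Let $u_1,\dots,u_N$ be a basis of $H^0(X,kM)$ that is orthonormal with respect to $e^{-k\psi}\nu$. Then $\psi_k:=k^{-1}\log\sum_i|u_i|^2$ converges uniformly to $\psi$~\cite{Tia90}. For a unit vector $c\in\C^N$ and $u=\sum_ic_iu_i$, we have $\psi_u\le\psi_k$. At each point of $X$, the average of $\psi_k-\psi_u$ over $c$ equals $k^{-1}\sum_{j<N}j^{-1}=O(k^{-1}\log k)$. Hence $\|\psi_k-\psi_u\|_{L^1(\nu)}=O(k^{-1}\log k)$ for some $c$.
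\end{proof}

\subsection{Convexity}
Let $\mu$ be a probability measure on $X$ with bounded density with respect to $\nu$. For a bounded $\om$-psh function $\f$, set
\[
f_{k,\mu}(\f):=\max_{0\ne u\in H^0(X,kM)}\Bigl(\int_X\psi_u\,d\mu-\log Z(u,\f)\Bigr).
\]
The expression being maximized is continuous in $u$ and invariant under scaling, so the maximum is attained on $U_k$. As $\psi_u\le0$ for $u\in U_k$, we get
\begin{equation}\label{equ:fZ}
\min_{u\in U_k}\log Z(u,\f)\le-f_{k,\mu}(\f).
\end{equation}
The functional $f_{k,\mu}$ is $\la$-Lipschitz for the sup norm, and $f_{k,\mu}(\f+c)=f_{k,\mu}(\f)+\la c$ for $c\in\R$. Taking powers of sections shows that $f_{k,\mu}\le f_{k',\mu}$ when $k$ divides $k'$.

\begin{thm}\label{thm:convex}
Let $(\f_t)$ be a subgeodesic of bounded $\om$-psh functions that is continuous in $t$ for the sup norm. Then $t\mapsto f_{k,\mu}(\f_t)$ is convex.
\end{thm}

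The proof uses the $L^{2/k}$ extension theorem with optimal constant. It follows from the optimal $L^2$ theorem of~\cite{GZ15} and an iteration due to Berndtsson and P\u{a}un; see~\cite[Corollary~3.2]{Cao17}. Note that $e^{\psi_u-\la\f}\nu$ is the intrinsic $L^{2/k}$ density of $u\in H^0(X,kK_X+k\la L)$, when $k\la L$ carries the metric $(he^{-\f})^{k\la}$. The special case that we need is the following.

\begin{lem}\label{lem:OT}
Let $\Delta\subset\C$ be a disc with center $z_0$, and let $(x,z)\mapsto\f_z(x)$ be a bounded $\om$-psh function on $X\times\Delta$. For each $0\ne u\in H^0(X,kM)$ there is a holomorphic map $z\mapsto u_z$ from $\Delta$ to $H^0(X,kM)$ such that $u_{z_0}=u$ and
\[
\frac1{|\Delta|}\int_\Delta Z(u_z,\f_z)\le Z(u,\f_{z_0}).
\]
Here $Z(0,\cdot):=0$, and the integral is taken with respect to Lebesgue measure.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
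Write $\f_z:=\f_{\operatorname{Re}z}$ and $f(z):=f_{k,\mu}(\f_z)$. Since $f$ is continuous and depends only on $\operatorname{Re}z$, it suffices to prove the sub-mean value inequality on a relatively compact disc $\Delta$ of the strip, with center $z_0$.

Let $u$ realize $f(z_0)$, scaled so that $Z(u,\f_{z_0})=1$, and let $(u_z)$ be given by Lemma~\ref{lem:OT}. The function $w(z):=\int_X\psi_{u_z}\,d\mu$ is subharmonic, and $w(z_0)=f(z_0)$. Outside the discrete set where $u_z=0$, the definition of $f$ gives
\[
w(z)\le f(z)+\log Z(u_z,\f_z).
\]
By Jensen's inequality, the last term has nonpositive mean over $\Delta$. Hence
\[
f(z_0)=w(z_0)\le\frac1{|\Delta|}\int_\Delta w\le\frac1{|\Delta|}\int_\Delta f.\qedhere
\]
\end{proof}

\subsection{Asymptotics along Bergman rays}
For a fixed section, the next result is a standard computation; compare~\cite{Berm16}. We also need the lower bound on $Z$ for sections that vary with $t$.

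\begin{prop}\label{prop:asym}
Let $\phi=\phi^{s,a}$ and $\rho_t=\rho_t^{s,a}$, with $a\in\R^N$. Let $0\ne u\in H^0(X,kM)$ and $B=B_u$.
\begin{itemize}
\item[(i)] We have $\liminf_{t\to+\infty}-t^{-1}\log Z(u,\rho_t)\ge\La_{\la,B}(\phi)$.
\item[(ii)] If $u_j\to u$ in $H^0(X,kM)$ and $t_j\to+\infty$, then
\[
\limsup_{j\to\infty}-t_j^{-1}\log Z(u_j,\rho_{t_j})\le\La_{\la,B}(\phi).
\]
\end{itemize}
\end{prop}

\begin{proof}
Set $g(v):=A(v)+v(B)+\la\phi(v)$ and $\La:=\La_{\la,B}(\phi)$.

We start with (i). Take a log resolution of $B+\sum_i\dv(s_i)$. Cover it by finitely many unit polydiscs, with algebraic coordinates $z_1,\dots,z_n$, such that $u$, the $s_i$ and the Jacobian are monomials times units near each closed polydisc. Let $v_y$ be the monomial valuation with weights $y\in\R^n_{\ge0}$. Where $|z_l|^2=e^{-ty_l}$ for all $l$, we have
\[
\rho_t=t\phi(v_y)+O(1),\qquad\psi_u=-tv_y(B)+O(1).
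\]
The contribution of the polydisc to $Z(u,\rho_t)$ is thus at most $Ct^n\int_{\R^n_{\ge0}}e^{-tg(v_y)}\,dy$. We have $g(v_y)\ge\La$ for rational $y$, and hence for all $y$ by continuity. Also $g(v_y)\ge\sum_ly_l-C$, since $\phi$ is bounded. For $t\ge1$ the contribution is therefore at most
\[
Ct^ne^{-(t-1)\La}\int_{\R^n_{\ge0}}e^{-g(v_y)}\,dy\le C't^ne^{-t\La},
\]
which proves (i).

For (ii), it is enough to show that each $v\in\Xdiv$ satisfies
\begin{equation}\label{equ:lower}
Z(u_j,\rho_{t_j})\ge C^{-1}e^{-t_jg(v)}\quad\text{for }j\gg1,
\end{equation}
with $C$ independent of $j$. For $v=v_\triv$ this follows from $\rho_t\le t\sup\phi+O(1)$.

Now let $v=c\ord_F$. Near a general point of $F$, choose coordinates $(z_1,z')$ on a neighborhood of the closed unit polydisc, with $F=\{z_1=0\}$. We may assume that the pull-back of $\nu$ is comparable to $|z_1|^{2A(\ord_F)-2}$ times Lebesgue measure there. Trivialize $kM$, and expand $u_j=\sum_lu_{j,l}(z')z_1^l$.

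Write $t=t_j$ and $r=e^{-ct/2}$. On $\{|z_1|\le r\}$ we have $|s_i|^2\le Ce^{-tv(s_i)}$, and so $\rho_t\le t\phi(v)+C$. Restricting the integral to this region and setting $z_1=rw$, we find
\[
Z(u_j,\rho_t)\ge C^{-1}e^{-t(A(v)+\la\phi(v))}\int_{|w|\le1,\ |z'|\le1}|u_j(rw,z')|^{2/k}|w|^{2A(\ord_F)-2}.
\]
By the sub-mean value inequality, the last integral is at least $C^{-1}$ times the supremum of $|u_j(rw,z')|^{2/k}$ over $|w|=1/2$, $|z'|\le1/2$. Take $l=\ord_F(u)$, and fix $z'$ with $|z'|\le1/2$ at which the coefficient of $z_1^l$ in $u$ does not vanish. By Cauchy's estimate, the supremum is at least
\[
C^{-1}\bigl(r^l|u_{j,l}(z')|\bigr)^{2/k}=C^{-1}e^{-tv(B)}|u_{j,l}(z')|^{2/k}.
\]
Since $u_{j,l}(z')$ has a nonzero limit,~\eqref{equ:lower} follows.
\end{proof}

\section{From upper Ricci bounds to stability}\label{sec:nec}

In view of the applications, we allow singular metrics in this section.

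\begin{defi}\label{defi:weak}
A bounded $\om$-psh function $\f$ has \emph{Ricci curvature at most $\la$ in the weak sense} if it satisfies~\eqref{equ:main} for some $\psi\in\PSH(\theta)$.
\end{defi}

For $\f\in\cH$, this means $\Ric(\om_\f)\le\la\om_\f$, by~\eqref{equ:ric}.

\begin{thm}\label{thm:nec}
If some bounded $\om$-psh function $\f_0$ has Ricci curvature at most $\la$ in the weak sense, then $D^+_\la\ge0$ on $\cH^\NA$.
\end{thm}

\begin{lem}\label{lem:nec}
Under this assumption, for each $\eta>0$ there exist $k$ and $C$ such that
\[
\min_{u\in U_k}\log Z(u,\f)\le-\la E(\f)+\eta\|\f-\f_0\|_\infty+C
\]
for all bounded $\om$-psh functions $\f$.
\end{lem}

\begin{proof}
Write $\MA(\f_0)=e^{\psi-\la\f_0}\nu$. For a nonzero section $u_0$ of some $kM$, consider the probability measure
\[
\mu:=Z(u_0,\f_0)^{-1}e^{\psi_{u_0}-\la\f_0}\nu,
\]
which has bounded density. A convergent sequence in $\PSH(\theta)$ is uniformly bounded above, so its exponentials converge in $L^1$. By Lemma~\ref{lem:dense}, we may therefore choose $k$ and $u_0$ so that $\mu-\MA(\f_0)$ has total variation at most $\eta/\la$.

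Set $f:=f_{k,\mu}$. For every $u$, Jensen's inequality gives
\[
\int_X(\psi_u-\psi_{u_0})\,d\mu\le\log\int_Xe^{\psi_u-\psi_{u_0}}\,d\mu=\log\frac{Z(u,\f_0)}{Z(u_0,\f_0)}.
\]
In other words, $u_0$ realizes $f(\f_0)$.

Let $(\f_t)_{t\in[0,1]}$ be the geodesic from $\f_0$ to $\f$, and $\dot\f_0$ its right derivative at $t=0$. Thus $|\dot\f_0|\le\|\f-\f_0\|_\infty$. Using Theorem~\ref{thm:convex}, and then $u_0$ as a competitor for $f(\f_t)$, we get
\[
f(\f)-f(\f_0)\ge\frac{f(\f_t)-f(\f_0)}t\ge-\frac1t\log\int_Xe^{-\la(\f_t-\f_0)}\,d\mu.
\]
By dominated convergence, letting $t\to0$ yields
\[
f(\f)-f(\f_0)\ge\la\int_X\dot\f_0\,d\mu\ge\la\int_X\dot\f_0\,\MA(\f_0)-\eta\|\f-\f_0\|_\infty.
\]
Since $E(\f_t)$ is affine in $t$,~\eqref{equ:conc} gives $E(\f)-E(\f_0)\le\int_X\dot\f_0\,\MA(\f_0)$. We conclude by~\eqref{equ:fZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
Let $\phi=\phi^{s,a}\in\cH^\NA$, with Bergman ray $(\rho_t)$, and fix $\eta>0$. We have $\|\rho_t-\f_0\|_\infty\le t\max_i|a_i|+O(1)$. By Lemma~\ref{lem:nec} and~\eqref{equ:slope}, there are $u_t\in U_k$ with
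\[
\liminf_{t\to+\infty}-t^{-1}\log Z(u_t,\rho_t)\ge\la E^\NA(\phi)-\eta\max_i|a_i|.
\]
Choose $t_j\to+\infty$ such that $u_{t_j}$ converges in $U_k$. Proposition~\ref{prop:asym}~(ii) then shows that $D^+_\la(\phi)\ge-\eta\max_i|a_i|$. Now let $\eta\to0$.
\end{proof}

\section{From stability to upper Ricci bounds}\label{sec:suff}

\begin{thm}\label{thm:suff}
If $D^+_\la$ is bounded below on $\cH^\NA$ by a positive multiple of $J^\NA$, then there exists $\f\in\cH$ with $\Ric(\om_\f)<\la\om_\f$.
\end{thm}

Neither the hypothesis nor the conclusion changes when $(L,\la)$ is replaced by $(rL,\la/r)$, so we may assume that $L$ is very ample. We fix constants in the following order.
\begin{itemize}
\item Choose $\e\in(0,\la/3)$ such that $D^+_\la\ge3\e J^\NA$.
\item Let $C_0>0$ be the constant in~\eqref{equ:MT} for $p=4\la$ and the volume form $\nu$.
\item Choose $\eta\in(0,1)$ so small that, with $\sigma:=1-\eta$,
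\begin{equation}\label{equ:eta}
\sigma(\la-2\e)>\la-3\e\qquad\text{and}\qquad\eta C_0\le2\e.
\end{equation}
\item Choose $m\ge2\la/\eta$ for which Proposition~\ref{prop:quant} holds, and set $N=\dim H^0(X,mL)$.
\end{itemize}
The constants $C$ below may depend on these choices.

\subsection{The estimate for Bergman potentials}

\begin{prop}\label{prop:berg}
There exist $k$ and $C$ such that
\[
f_{k,\nu}(\rho^{s,a}_1)\ge(\la-2\e)\bar a+2\e\max_ia_i-C
\]
for every orthonormal basis $s$ of $H^0(X,mL)$ and every $a\in\R^N$.
\end{prop}

\begin{proof}
Adding $c\in\R$ to all the $a_i$ increases both sides by $\la c$. We may thus assume that $\max_ia_i=0$. Let $\cK$ be the compact set of pairs $(s,a)$ with $s$ orthonormal, $\max_ia_i=0$ and $\min_ia_i=-1$. Set
\[
g_k(t,s,a):=f_{k,\nu}(\rho^{s,a}_t)-(\la-2\e)t\bar a.
\]
We must show that $g_k$ is bounded below on $\R_{\ge0}\times\cK$ for some $k$. This function is continuous, and convex in $t$ by Theorem~\ref{thm:convex}.

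Let $(s,a)\in\cK$ and $\phi=\phi^{s,a}$. Then $J^\NA(\phi)=-E^\NA(\phi)$ and $\bar a<0$. The hypothesis, Proposition~\ref{prop:quant}~(ii) and~\eqref{equ:eta} give
\[
\sup_B\La_{\la,B}(\phi)\ge(\la-3\e)E^\NA(\phi)\ge\sigma^{-1}(\la-3\e)\bar a>(\la-2\e)\bar a.
\]
So there are $k$ and $u\in H^0(X,kM)$ with $\La_{\la,B_u}(\phi)>(\la-2\e)\bar a$. By Proposition~\ref{prop:asym}~(i), $g_k(t,s,a)\to+\infty$ as $t\to+\infty$.

Choose $t_0>0$ with $g_k(t_0,s,a)>g_k(0,s,a)$. This inequality persists on a neighborhood $W$ of $(s,a)$ in $\cK$. By convexity, $g_k(t,\cdot)\ge g_k(0,\cdot)$ on $W$ for all $t\ge t_0$. Hence $g_k$ is bounded below on $\R_{\ge0}\times W$. Finally, cover $\cK$ by finitely many such neighborhoods, and replace the corresponding integers $k$ by a common multiple.
\end{proof}

We fix this value of $k$ for the rest of the proof.

\subsection{A Moser--Trudinger inequality with a moving divisor}\label{sec:MT}

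\begin{prop}\label{prop:MT}
There is a constant $C$ with the following property. For each $\f\in\cE^1$ with $\sup\f=0$, there exists $u\in U_k$ such that
\[
\log\int_Xe^{\sigma\psi_u-\la\f}\,d\nu\le-(\la-\e)E(\f)+C.
\]
\end{prop}

\begin{proof}
Assume first that $\f\in\cH$. Let $(s,a)$ be given by Proposition~\ref{prop:quant}~(i), and set $\rho:=\rho_1^{s,a}$. By Proposition~\ref{prop:berg} and~\eqref{equ:fZ}, some $u\in U_k$ satisfies
\begin{equation}\label{equ:H1}
\log Z(u,\rho)\le-(\la-2\e)E(\f)+C.
\end{equation}
We write
\[
\sigma\psi_u-\la\f=\sigma(\psi_u-\la\rho)+\sigma\la(\rho-\sigma\f)-\la(1-\sigma^2)\f,
\]
and apply H\"older's inequality with exponents $1/\sigma$, $2/\eta$ and $2/\eta$. Since $\f\le0$ and $1-\sigma^2\le2\eta$, this gives
\[
\int_Xe^{\sigma\psi_u-\la\f}\,d\nu\le Z(u,\rho)^\sigma\Bigl(\int_Xe^{\frac{2\sigma\la}\eta(\rho-\sigma\f)}\,d\nu\Bigr)^{\eta/2}\Bigl(\int_Xe^{-4\la\f}\,d\nu\Bigr)^{\eta/2}.
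\]
The middle factor is bounded independently of $\f$, because $2\sigma\la/\eta\le m$ and $\int_Xe^{m(\rho-\sigma\f)}\om^n=N$. By~\eqref{equ:H1} and~\eqref{equ:MT}, the logarithm of the right-hand side is thus at most
\[
-\bigl(\sigma(\la-2\e)+\tfrac12\eta C_0\bigr)E(\f)+C.
\]
As $E(\f)\le0$, the desired inequality follows from~\eqref{equ:eta}.

In general, write $\f$ as a decreasing limit of potentials $\f_j\in\cH$. Then $\sup\f_j\to0$ and $E(\f_j)\to E(\f)$. Apply the first case to $\f_j-\sup\f_j$, extract a convergent subsequence of the resulting sections in $U_k$, and use Fatou's lemma.
\end{proof}

\subsection{A minimax problem}
We next replace the singular weights $\sigma\psi_u$ by smooth ones. For $p=(u,r)\in\cP:=U_k\times(0,1]$, set
\[
\chi_p:=\frac\sigma k\log(|u|^2+r)\in C^\infty(X).
\]
Since $\psi_u$ and the constant functions are $\theta$-psh, $\chi_p$ is $\sigma\theta$-psh. With $\beta:=\e\sigma/(2kC_0)$, define
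\[
\Psi_p(\f):=\beta\log r-\log\int_Xe^{\chi_p-\la\f}\,d\nu,\qquad\Psi(\f):=\sup_{p\in\cP}\Psi_p(\f).
\]
This makes sense whenever $\f$ is the sum of an element of $\cE^1$ and a continuous function. For such $\f$, the integral is finite, continuous in $p$, and bounded below by a positive constant independent of $p$. Because of the term $\beta\log r$, the sets $\{p\in\cP\mid\Psi_p(\f)\ge c\}$ are therefore compact. In particular, the supremum is attained.

The functional $\Psi$ is nondecreasing, and $F:=\Psi-\la E$ is invariant under the addition of constants.

\begin{lem}\label{lem:min}
The functional $F$ attains its minimum on $\cE^1$.
\end{lem}

\begin{proof}
Let $\f\in\cE^1$ with $\sup\f=0$. Take $u$ as in Proposition~\ref{prop:MT}, and set $r:=e^{kC_0E(\f)/\sigma}$ and $p:=(u,r)$. We have $e^{\chi_p}\le e^{\sigma\psi_u}+r^{\sigma/k}$, and $r^{\sigma/k}\int_Xe^{-\la\f}\,d\nu\le e^{C_0}$ by~\eqref{equ:MT}. Hence
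\[
\log\int_Xe^{\chi_p-\la\f}\,d\nu\le-(\la-\e)E(\f)+C.
\]
Since $\beta\log r=\frac\e2E(\f)$, we obtain $F(\f)\ge-\frac\e2E(\f)-C$.

It is thus enough to minimize $F$ on a compact set of the form $\{\sup\f=0,\ E(\f)\ge-C\}$. On this set $e^{-\la\f}$ is bounded in $L^4(\nu)$ by~\eqref{equ:MT}, so it depends continuously on $\f$ in $L^1(\nu)$. Each $\Psi_p$ is therefore continuous there, and $F$ is lower semicontinuous.
\end{proof}

\begin{lem}\label{lem:EL}
If $\f\in\cE^1$ minimizes $F$, then it satisfies~\eqref{equ:main} for some smooth $\sigma\theta$-psh function $\psi$.
\end{lem}

\begin{proof}
For $p\in\cP$, let $\mu_p=c_pe^{\chi_p-\la\f}\nu$ be normalized to have mass one. Both $c_p>0$ and $\mu_p$ depend continuously on $p$. Let $\cP_0$ be the compact set of all $p$ with $\Psi_p(\f)=\Psi(\f)$.

Fix $g\in C^0(X)$. For $t>0$, let $p_t$ realize $\Psi(\f+tg)$. We use in turn the minimality of $\f$, the inequality $P(\f+tg)\le\f+tg$, and Jensen's inequality:
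\begin{align*}
\la\bigl(E(P(\f+tg))-E(\f)\bigr)&\le\Psi(P(\f+tg))-\Psi(\f)\\
&\le\Psi_{p_t}(\f+tg)-\Psi_{p_t}(\f)\\
&=-\log\int_Xe^{-\la tg}\,d\mu_{p_t}\le\la t\int_Xg\,d\mu_{p_t}.
\end{align*}
We also have $\Psi_{p_t}(\f)\ge\Psi(\f)-2\la t\|g\|_\infty$. So, along some sequence $t\to0$, $p_t$ converges to a point of $\cP_0$. By~\eqref{equ:diff}, it follows that
\[
\int_Xg\,\MA(\f)\le\max_{p\in\cP_0}\int_Xg\,d\mu_p.
\]

This holds for all $g\in C^0(X)$. By the Hahn--Banach theorem, $\MA(\f)$ belongs to the weakly compact convex set of measures $\int_{\cP_0}\mu_p\,d\pi(p)$, where $\pi$ is a probability measure on $\cP_0$. Thus~\eqref{equ:main} holds with
\[
\psi:=\log\int_{\cP_0}c_pe^{\chi_p}\,d\pi(p).
\]
This function is smooth, since $p\mapsto\chi_p$ is continuous from the compact set $\cP_0$ to $C^\infty(X)$. It is $\sigma\theta$-psh, being the logarithm of an integral of exponentials of $\sigma\theta$-psh functions.
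\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suff}]
Let $\f$ and $\psi$ be given by Lemmas~\ref{lem:min} and~\ref{lem:EL}. The density of $\MA(\f)$ lies in $L^4$, so $\f$ is continuous by Ko{\l}odziej's theorem~\cite{Kol98} and uniqueness in $\cE^1$. By~\cite{ST11}, a bounded $\om$-psh solution of $\om_\f^n=e^{G(\f,x)}\om^n$ is smooth when $G\in C^\infty(\R\times X)$. Hence $\f\in\cH$, and~\eqref{equ:ric} gives
\[
\la\om_\f-\Ric(\om_\f)=\theta+dd^c\psi\ge\eta\theta>0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem A}
The implication (ii)$\Rightarrow$(i) is Theorem~\ref{thm:suff}. Conversely, suppose that a K\"ahler form in $c_1(L)$ satisfies (i). By compactness of $X$, it satisfies the same strict inequality for some rational $\la'\in(0,\la)$. Then $K_X+\la'L$ and $K_X+\la L$ are ample, and $D^+_{\la'}\ge0$ by Theorem~\ref{thm:nec}. Lemma~\ref{lem:mono} now gives $D^+_\la\ge(\la-\la')J^\NA$.\qed

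\section{The least upper Ricci bound}\label{sec:appl}

\subsection{Proof of Theorem B}
Assume that $K_X$ is not nef, so that $\la_+(L)\ge\tau(L)>0$. Let $\la>\tau(L)$ be rational. If $\la>\la_+(L)$, then $D^+_\la\ge0$ by Theorem~A. Conversely, suppose that $D^+_\la\ge0$. By Lemma~\ref{lem:mono}, every rational $\la'>\la$ satisfies (ii) of Theorem~A, and so $\la_+(L)\le\la$. This proves that
\begin{equation}\label{equ:threshold}
\la_+(L)=\inf\{\la\in\Q\mid\la>\tau(L)\text{ and }D^+_\la\ge0\text{ on }\cH^\NA\}.
\end{equation}
The first assertion of Theorem~B now follows from Proposition~\ref{prop:minimax}.

If $L=-K_X$, then $\tau(L)=1$ and $T_{K_X+\la L}=(\la-1)T_L$. The condition on $\mu$ becomes
\[
\la\bigl(T_L(\mu)-S_L(\mu)\bigr)\ge T_L(\mu)-A(\mu).
\]
Both sides vanish for the Dirac mass at $v_\triv$. For any other $\mu$, Lemma~\ref{lem:AST} gives $T_L(\mu)-S_L(\mu)\ge T_L(\mu)/(n+1)>0$. The second assertion follows.\qed

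\subsection{Proof of Corollary C}
When $K_X$ is nef we have $\la_+(L)=\tau\le0$, as recalled in the introduction, and (i) is clear. Assume now that $\tau>0$. Let $\tau<\tau'<\la$, with $\tau'$ and $\la$ rational. Since $|K_X+\tau'L|_\Q$ is nonempty, we have $T_{K_X+\la L}\ge(\la-\tau')T_L$. Letting $\tau'\to\tau$ and applying Lemma~\ref{lem:AST}, we get
\[
A(\mu)+T_{K_X+\la L}(\mu)\ge\Bigl(\delta+\frac{n+1}n(\la-\tau)\Bigr)S_L(\mu).
\]
The factor in parentheses is at least $\la$ when $\la\ge\tau+n(\tau-\delta)$. The upper bound in (i) thus follows from Theorem~B. By Mori's cone theorem, $\tau\le n+1$; see~\cite{KM98}. Since $\delta>0$, we conclude that $\la_+(L)<(n+1)^2$.

Now let $L=-K_X$, so that $\tau=1$. If $\delta\ge1$, then (i) gives $\la_+(L)=1$. If $\delta<1$, then (i) gives the upper bound in (ii). For the lower bound, take $v$ with $A(v)<S_L(v)$. Theorem~B and the inequality $T_L(v)\le(n+1)S_L(v)$ yield
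\[
\la_+(L)\ge1+\frac{S_L(v)-A(v)}{T_L(v)-S_L(v)}\ge1+\frac1n\Bigl(1-\frac{A(v)}{S_L(v)}\Bigr).
\]
It remains to take the supremum over $v$.\qed

\subsection{Singular metrics and finite covers}
Theorem~\ref{thm:nec} applies to singular metrics, whereas Theorem~\ref{thm:suff} produces smooth ones. Combining them with Lemma~\ref{lem:mono} gives a regularization result.

\begin{cor}\label{cor:weak}
Let $\la\in\Q_{>0}$, with $K_X+\la L$ ample. If some bounded $\om$-psh function has Ricci curvature at most $\la$ in the weak sense, then $\la_+(L)\le\la$.
\end{cor}

\begin{cor}\label{cor:cover}
Let $\pi\colon X\to Y$ be a finite surjective morphism of projective manifolds, and let $L=\pi^*L_Y$ with $L_Y$ ample. Then $\la_+(L)\le\max\{\tau(L),\la_+(L_Y)\}$. In particular, $\la_+(L)\le n+1$ whenever $L$ is ample and globally generated.
\end{cor}

\begin{proof}
We may assume that $\tau(L)>0$. Let $\la$ be a rational number larger than the maximum. Pick $\om_Y\in c_1(L_Y)$ such that $\gamma:=\la\om_Y-\Ric(\om_Y)>0$. A smooth potential of $\pi^*\om_Y$ satisfies~\eqref{equ:main} with $\theta+dd^c\psi=\pi^*\gamma+[R]\ge0$, where $R$ is the ramification divisor. So Corollary~\ref{cor:weak} applies. For the last assertion, take $Y=\P^n$ and use $\tau(L)\le n+1$.
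\end{proof}

\subsection{The toric case}

\begin{proof}[Proof of Corollary D]
Write $\ell_i(x)=\langle x,\xi_i\rangle+c_i$, and let $D_i$ be the toric prime divisor attached to $\xi_i$. Thus $L=\sum_ic_iD_i$ and $K_X=-\sum_iD_i$. In particular, $K_X$ is not nef. Let $\la>\tau(L)$ be rational. The polytope of $K_X+\la L$ is
\[
Q=\{x\mid\langle x,\xi_i\rangle+\la c_i\ge1\text{ for all }i\}.
\]

Assume first that $\la>\la_+(L)$. Let $v_\xi$ be the toric valuation defined by a lattice vector $\xi$. By~\cite[\S7]{BlJ20},
\[
S_L(v_\xi)=\langle b,\xi\rangle-\min_P\langle\cdot,\xi\rangle,\qquad
T_{K_X+\la L}(v_\xi)=\max_Q\langle\cdot,\xi\rangle-\min_Q\langle\cdot,\xi\rangle.
\]
We also have $\min_Q\langle\cdot,\xi\rangle=A(v_\xi)+\la\min_P\langle\cdot,\xi\rangle$, because both sides are linear on the cones of the fan and agree at the $\xi_i$. Theorem~A and Proposition~\ref{prop:minimax} therefore give $\max_Q\langle\cdot,\xi\rangle\ge\la\langle b,\xi\rangle$. For $\xi=-\xi_i$, this says that $\la\ell_i(b)\ge1$.

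Conversely, assume that $\la\ell_i(b)\ge1$ for all $i$. The polytope $\la(P-b)$ has barycenter $0$. By~\cite[Theorem~1.1]{BB13}, applied to this polytope, there is a smooth convex function $g$ on $\R^n$ such that $g(y)-\max_P\langle\cdot,y\rangle$ is bounded and
\[
\det D^2g=c\,e^{\la\langle b,y\rangle-\la g}
\]
for some $c>0$. Via $y_l=\log|z_l|^2$, the function $g$ defines a bounded psh metric on $L$. Its Monge--Amp\`ere measure puts no mass on the toric boundary.

The point $\la b$ is rational and lies in $Q$. For $k$ divisible enough, the character $z^{k\la b}$ thus defines a section $u$ of $k(K_X+\la L)$, with $B_u=\sum_i(\la\ell_i(b)-1)D_i$. The equation for $g$ is exactly~\eqref{equ:main}, with $\psi$ equal to $\psi_u$ plus a constant. Corollary~\ref{cor:weak} gives $\la_+(L)\le\la$.
\end{proof}

\begin{exam}
Let $L=-K_X$. If $X$ is the blow-up of $\P^2$ at one point, the numbers $\ell_i(b)$ are $\frac56,\frac{13}{12},\frac{13}{12},\frac76$. Hence $\delta(L)=\frac67$ and $\la_+(L)=\frac65$. If $X$ is the blow-up at two points, they are $\frac{19}{21},\frac{19}{21},\frac{23}{21},\frac{23}{21},\frac{25}{21}$. Hence $\delta(L)=\frac{21}{25}$ and $\la_+(L)=\frac{21}{19}$.
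\end{exam}

\begin{rmk}
The proof of Corollary~D shows that Dirac masses suffice in Theorem~B when $X$ is toric. We do not know whether they suffice for all Fano manifolds. Nor do we know whether the bound $\la_+(L)\le n+1$ of Corollary~\ref{cor:cover}, which is attained on $\P^n$, holds for every ample line bundle.
\end{rmk}

\end{document}
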